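# The Interactive Capacity of the Binary Symmetric Channel with Feedback

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the simulation of arbitrary two-party protocols over a binary symmetric channel with crossover probability $\varepsilon$ and noiseless feedback. The interactive capacity is shown to be $1-\Theta(\sqrt\varepsilon)$ as $\varepsilon\to0$. The converse allows variable-length codes, shared randomness, and an adaptive order of speaking. Hence Pankratov's rate $1-O(\sqrt\varepsilon)$ has the optimal order, and the rate $1-\Theta(\varepsilon\log\frac1\varepsilon)$ of Gelles and Haeupler for alternating protocols does not extend to general protocols.

**Index Terms.** Interactive coding, Feedback, Channel capacity, Variable-length codes, Pointer jumping.

## I. Introduction

Coding for interactive communication was introduced by Schulman [1]. He showed that any $n$-bit conversation can be carried out reliably with $O(n)$ uses of a binary symmetric channel (BSC). The best possible ratio of $n$ to the number of channel uses is called the *interactive capacity* [2]. It is at most the Shannon capacity $1-h(\varepsilon)$, and it can be smaller, because a party does not know its next message until it has understood the previous one. In this paper, we study the interactive capacity when the sender of each bit learns which bit was received. We place no restriction on the protocol to be simulated, so the next speaker may depend on what has been said so far.

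### A. Related Works

Without feedback, Kol and Raz [2] proved the upper bound $1-\Omega(\sqrt{h(\varepsilon)})$ for codes with a predetermined order of speaking. Haeupler [3] attained the rate $1-O(\sqrt\varepsilon)$ for alternating protocols, to which that bound does not apply. He conjectured that this order is optimal, on the grounds that checking for errors once every $r$ bits loses about $1/r+\varepsilon r$ in rate. Efremenko, Kol, Paramonov, and Saxena [4] showed that the rate for protocols with an arbitrary order of speaking is bounded away from one. Ben-Yishai, Kim, Ordentlich, and Shayevitz [5] compare the various definitions of capacity.

With feedback, both parties know every received bit, so they always agree on who speaks next [6]. Pankratov [7] obtained the rate $1-O(\sqrt\varepsilon)$ in this model. Gelles and Haeupler [8] then showed that the square root can be avoided for *alternating* protocols, where the optimal rate is $1-\Theta(h(\varepsilon))$, even under adversarial errors. Making a protocol alternating can double its length, so their result does not determine the capacity for general protocols. To our knowledge, the rate loss for general protocols was known only to lie between the orders $\varepsilon\log\frac1\varepsilon$ and $\sqrt\varepsilon$.

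### B. Main Contributions

We show that the rate loss has order $\sqrt\varepsilon$. The direct part is known, and we include a short proof for completeness. Our contribution is the converse, which has two main ingredients.

1. We construct a pointer-jumping protocol in which Bob occasionally delivers a long message. The inputs are correlated so that long messages are much more frequent just off the correct path than on it. A random error in one of Alice's bits is then likely to start a long and useless transmission.
2. Correlated inputs might also let a code save transmissions. We show that such savings cannot offset the loss. The argument counts Alice's channel uses, rather than the information they carry, and it uses long messages at every scale.

Several tools come from earlier work. Cutting a feedback code at the time when a posterior probability crosses a threshold is the method of Berlin, Nakiboğlu, Rimoldi, and Telatar [9] for Burnashev's converse [10]. Truong and Tan [11] applied it to the posterior mass of a set of messages, and our sets are subtrees. Conditioning on auxiliary variables that make the inputs independent is standard in information complexity [12]. Inequality (6) is a form of the area theorem [13]. The principle behind Lemma 6, that information sent about a vertex not yet located is mostly wasted, appears in [2], [14].

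### C. Organization of the Paper

Section II gives the model and Section III states the result. Sections IV and V prove achievability and the converse. Four technical lemmas are proved in the appendices.

### D. Notational Conventions

Logarithms are to base 2. The binary entropy and binary divergence are $h(\cdot)$ and $d(\cdot\|\cdot)$. We write $Z^t=(Z_1,\dots,Z_t)$, and $M_{-v}$ for a family $M$ with coordinate $v$ removed. Mutual information given an event is computed under the conditional law.

We use two elementary facts. If $Q$ is independent of $G$, and $G'$ is a function of $G$, then
$$I(Q;Z\mid G')=I(Q;Z,G')\le I(Q;Z,G)=I(Q;Z\mid G).\tag{1}$$
For any event $\mathcal F$, data processing and $(1-x)\log(1-x)\ge-x\log e$ give
$$D(P\|P')\ge P(\mathcal F)\log\frac{P(\mathcal F)}{e\,P'(\mathcal F)}.\tag{2}$$

## II. Problem Setting

Throughout, $0<\varepsilon<1/2$.

**Definition 1.** A *protocol tree of depth $n$* assigns each binary string of length less than $n$, called a node, to Alice or to Bob. Alice's input $x$ specifies a bit at each of her nodes, and Bob's input $y$ specifies a bit at each of his. The *transcript* is the $n$-bit string obtained from the empty string by repeatedly appending the bit specified at the current node.

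**Definition 2.** A *feedback code* for a protocol tree consists of:

- a random seed, known to both parties and independent of the inputs;
- a rule that maps the seed and the received bits $Z^{t-1}$ to "Alice", "Bob", or "stop";
- encoders, with which the chosen party computes a bit from its input, the seed, and $Z^{t-1}$;
- decoders, with which each party estimates the transcript from its input, the seed, and all received bits.

Each transmitted bit is flipped independently with probability $\varepsilon$, and both parties observe the result $Z_t$. Let $T$ be the number of channel uses. The *length* of the code is $\max_{x,y}\mathbb E[T]$. Its *error probability* is the maximum over $(x,y)$ of the probability that either estimate is wrong.

**Definition 3.** A rate $R>0$ is *achievable* if every sequence of protocol trees of depths $n=1,2,\dots$ admits feedback codes of length at most $n/R+o(n)$ and error probability $o(1)$. The *interactive capacity with feedback*, $C_{\mathrm{fb}}(\varepsilon)$, is the supremum of the achievable rates.

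## III. Main Result

**Theorem 1.** *There is an absolute constant $c>0$ such that, for all $0<\varepsilon<1/2$,*
$$1-4\sqrt\varepsilon\;\le\;C_{\mathrm{fb}}(\varepsilon)\;\le\;1-c\sqrt\varepsilon .$$

*Proof.* The two bounds are Proposition 2 in Section IV and Proposition 11 in Section V. ∎

We make four remarks.

1. The code for the lower bound is deterministic and has fixed length. The upper bound holds for all codes in Definition 2, even if only Alice has to recover the transcript.
2. A fixed-length code that withstands every pattern of at most an $\varepsilon$ fraction of flips also works over the BSC with crossover probability $\varepsilon/2$. Hence the restriction to alternating protocols in [8] cannot be removed, for either random or adversarial noise. Table I summarizes the comparison.
3. In the hard tree, the order of speaking depends on the transcript. We make no claim about trees whose order of speaking is fixed but not alternating.
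4. The proof gives $c=2^{-147}$, which we have not tried to optimize. The theorem determines the order of the loss as $\varepsilon\to0$, but not its leading constant.

**Table I.** Rate loss over the BSC as $\varepsilon\to0$.

| | No feedback | Feedback |
|---|---|---|
| Alternating protocols | $O(\sqrt\varepsilon)$ [3] | $\Theta(\varepsilon\log\frac1\varepsilon)$ [8] |
| Arbitrary protocols | $\Omega(1)$ [4] | $\Theta(\sqrt\varepsilon)$, Theorem 1 |

## IV. Achievability Proof

The order of the following bound is due to Pankratov [7]. The code is a rewind-if-error scheme [1] in which the senders confirm their own bits, as in the scheme of Yamamoto and Itoh [15].

**Proposition 2 (Achievability).** $C_{\mathrm{fb}}(\varepsilon)\ge1-4\sqrt\varepsilon$.

*Proof.* We may assume $\varepsilon<1/16$. Put $r=\lfloor\varepsilon^{-1/2}\rfloor$. Extend the tree to infinite depth by giving all new nodes to Alice, with input bit 0.

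*Step 1: The code.* The parties keep a common string, initially empty, made of $r$-bit blocks. In each iteration they run the protocol uncoded for $r$ steps from this string, appending the received bits. Each party then sends a verdict bit. It equals 1 if the string disagrees with that party's input at one of its nodes, and 0 otherwise. If either verdict is received as 1, the last two blocks are deleted, or the only block if there is just one. After a fixed number of iterations, both parties output the first $n$ bits.

*Step 2: Progress.* Let $\Phi$ be the number of leading blocks that agree with the transcript, minus the number of remaining blocks. The net effect of an iteration is to append one block, delete one block, or leave the string empty. So $\Phi$ falls by at most 1.

An iteration with no flipped bit raises $\Phi$ by 1. If the string was correct, a correct block is appended. Otherwise the owner of the first wrong bit sends the verdict 1, and the new block and one incorrect trailing block are deleted.

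*Step 3: The rate.* Iterations contain a flip independently, each with probability at most $(r+2)\varepsilon$. After $N$ iterations, $\Phi\ge N(1-2(r+2)\varepsilon)-o(N)$ with probability tending to one. The code therefore achieves the rate
$$\frac{r\,(1-2(r+2)\varepsilon)}{r+2}=1-\frac2{r+2}-2r\varepsilon\ge1-4\sqrt\varepsilon.\qquad∎$$

## V. Converse Proof

We first describe the argument informally. In each round, Alice sends one bit and Bob replies with a word. On the correct path, the word has length of order $\varepsilon^{-1/2}$ with probability of order $\sqrt\varepsilon$. After a wrong bit from Alice, it has this length with constant probability. A code that confirms Alice's bit before each long word pays order $\sqrt\varepsilon$ per round. A code that does not confirm wastes order $\varepsilon\cdot\varepsilon^{-1/2}$ per round.

The difficulty is that Bob's input now contains information about Alice's. We must show that exploiting it saves less than this loss. Words of intermediate lengths serve this purpose: they penalize a code in which Alice deliberately makes her bit unreliable in order to convey something else.

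### A. The Tree and the Input Distribution

Fix the absolute constants
$$\delta=2^{-130},\qquad k=16/\delta,\qquad\theta=2^{-k/2}.$$
Let $\ell$ be the least integer with $4^{1-\ell}\le\varepsilon$, so that $\ell\ge2$ and $2^\ell<4/\sqrt\varepsilon$. Put $w_i=1/(4i^2)$ for $1\le i<\ell$, and $w_\ell=1-\sum_{i<\ell}w_i\ge1/2$. For $1\le i\le\ell$, define
$$L_i=k\lceil2^iw_i\rceil,\qquad g_i=4^{-i}w_i^{-2}.\tag{3}$$
Note that $g_\ell\le\varepsilon$.

A *word of class $i$* is a header followed by $L_i$ arbitrary bits. The header is $0^{i-1}1$ if $i<\ell$, and $0^{\ell-1}$ if $i=\ell$. Let $\mathcal B_i$ be the set of these words. Their union $\mathcal B$ is a complete prefix code, so $p(b)=2^{-|b|}$ is a distribution on $\mathcal B$. The class probabilities $\eta_i=p(\mathcal B_i)$ satisfy $2^{-i}\le\eta_i\le2^{1-i}$. Hence
$$\mu:=1+\sum_bp(b)|b|\le3+3k\le4k.$$

A *round* consists of one bit from Alice followed by one word of $\mathcal B$ from Bob. The hard tree consists of successive rounds, cut off at depth $n$. Put $m=\lfloor n/\mu-n^{2/3}\rfloor$. Let $\mathcal V_j=(\{0,1\}\times\mathcal B)^{j-1}$ be the set of *vertices* at which round $j$ can start, and let $\mathcal V=\bigcup_{j\le m}\mathcal V_j$.

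Independently for each $v\in\mathcal V$, draw the following variables.

- The bits $A_v$ and $S_v$ are uniform, $K_v$ is Bernoulli($\delta$), and $U_v\sim p$. These four are independent.
- Given them, $O_v\sim p$ if $K_v=0$. If $K_v=1$, then $O_v$ has class $i$ with probability $w_i$ and is uniform within its class.

Set $B_v(A_v)=U_v$ and $B_v(1-A_v)=O_v$. Alice holds $X=(A_v)_v$, and her bit at $v$ is $A_v$. Bob holds $Y=(B_v(0),B_v(1))_v$, and his bits after $va$ spell the word $B_v(a)$. All other input bits are 0. Neither party is given $K$ or $S$.

The correct path starts at the root $V_1$ and continues by $V_{j+1}=(V_j,A_{V_j},U_{V_j})$. Put $W=V_{m+1}$. The pairs $Q_v=(K_v,O_v)$ are independent of each other and of $(X,W)$.

For the analysis, define
$$M_v=S_v(1-K_v),\qquad\Xi=\big(M,\ (A_v)_{v:M_v=0}\big).$$
Given $\Xi$, the inputs $X$ and $Y$ are independent. Indeed, at each vertex either $A_v$ is fixed, or $K_v=0$ and $A_v,B_v(0),B_v(1)$ are independent.

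Now take feedback codes for the hard trees, with lengths $N_n=O(n)$ and vanishing error probability. All asymptotics are for fixed $\varepsilon$ and $n\to\infty$. By Chebyshev's inequality, $|W|\le n$ with probability $1-o(1)$, and then the transcript determines $W$. Aborting at time $n^2$ adds $o(1)$ to the error probability.

Alice therefore recovers $W$ with average error probability $e_n=o(1)$. By Markov's inequality, some seed has conditional error probability at most $\sqrt{e_n}$ and conditional expected length at most $N_n/(1-\sqrt{e_n})$. We fix this seed. The code is now deterministic, $T$ is bounded, and
$$\mathbb E[T]\le(1+o(1))N_n,\qquad P_{\mathrm e}:=\mathbb P(\hat W(X,Z)\ne W)=o(1),\tag{4}$$
where $Z=Z^T$. Let $T_A$ and $T_B$ be the numbers of channel uses by Alice and by Bob.

### B. Wasted Information

The information that Bob and Alice reveal beyond the correct path is measured by
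$$\Omega=I(Y;Z\mid X,W),\qquad\Psi=I(X;Z\mid\Xi,Y,W).$$
For each vertex, also put $\omega_v=I(Q_v;Z\mid X,W,M_{-v})$.

**Lemma 3.** *We have*
$$\mathbb E[T_B]\ge m(\mu-1)+\Omega-o(m),\tag{5}$$
$$\sum_{v\in\mathcal V}\omega_v\le2\Omega.\tag{6}$$

*Proof.* Given $X$ and the past, a use by Alice carries no information about $Y$, and a use by Bob carries at most one bit. Hence
$$\mathbb E[T_B]\ge I(Y;Z\mid X)=I(W;Z\mid X)+\Omega .$$
Given $X$, the words on the path are i.i.d. with law $p$, so $H(W\mid X)=m(\mu-1)$. Fano's inequality gives $H(W\mid X,Z)=o(m)$. This proves (5).

The set $\mathcal S=\{u:S_u=1\}$ is independent of $(Q,X,W,Z)$. Moreover, $M_{-v}$ is a function of $\mathcal S\setminus\{v\}$ and $Q_{\mathcal S\setminus\{v\}}$. By (1),
$$\omega_v\le\mathbb E_{\mathcal S}\,I(Q_v;Z\mid X,W,Q_{\mathcal S\setminus\{v\}})=2\,\mathbb E_{\mathcal S}\big[\mathbf 1\{v\notin\mathcal S\}\,I(Q_v;Z\mid X,W,Q_{\mathcal S})\big].$$
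For each fixed set $s$, (1) and the chain rule give
$$\sum_{v\notin s}I(Q_v;Z\mid X,W,Q_s)\le I(Q;Z\mid X,W)\le\Omega .$$
The last step holds because $Z$ depends on $Q$ only through $(X,Y)$. This proves (6). ∎

### C. Stopping Times

For $u\in\mathcal V_i$ with $i\le m+1$, let $\pi_t(u)=\mathbb P(V_i=u\mid X,M,Z^t)$. For $0\le j\le m$, define
$$\tau_j=\min\{t:\pi_t(V_{j+1})\ge\theta\},$$
with $\tau_j=T$ if there is no such time. Since $\pi_t(V_{j+1})\le\pi_t(V_j)$, we have $0=\tau_0\le\tau_1\le\dots\le\tau_m$. The intervals $(\tau_{j-1},\tau_j]$ are therefore disjoint. We will show that Alice transmits in almost all of them.

In what follows, $v$ denotes a vertex in $\mathcal V_j$. Let $\pi^v_t$ be the function $\pi_t$ evaluated with $M_v$ replaced by 1. It is well defined because every history of the code has positive probability under every $(X,M)$. Let
$$\Gamma_v=\big(M_{-v},\ (A_u)_{u\ne v:\,M_u=0},\ (A_u)_{u\text{ a strict ancestor of }v}\big).$$
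A *context at $v$* is an event $\mathcal C$ of positive probability that specifies the value of $\Gamma_v$ and that $V_j=v$.

For a history $z$ of length $t$, we have $\mathbb P(Z^t=z\mid X,Y)=f^A_z(X)f^B_z(Y)$. The two factors collect the channel transition probabilities of Alice's uses and of Bob's uses. Suppressing the dependence on $\Gamma_v$, define
$$\alpha_z(a)=\mathbb E[f^A_z(X)\mid\Gamma_v,A_v=a],\qquad\rho^v_t=\frac{\alpha_{Z^t}(A_v)}{\alpha_{Z^t}(1-A_v)}.$$
Thus $\rho^v_t$ is the likelihood ratio that Alice's transmissions provide in favor of her true bit at $v$. It starts at 1 and changes only when Alice transmits.

**Lemma 4.** *Fix $v$ and a context $\mathcal C$ at $v$.*

*(a) Given $\mathcal C$, the variables at $v$ have their prior law. Given also these variables, the history $z$ has probability $\alpha_z(A_v)\beta_z(B_v(0),B_v(1))$, for a function $\beta_z$ determined by $\mathcal C$. This function is unchanged when $z$ is extended by a use of Alice.*

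*(b) The quantity $\pi^v_t(v)$ is a function of $(\Gamma_v,Z^t)$, and it does not change when Alice transmits.*

*(c) Let $\beta^a_z(b)$ be the mean of $\beta_z$ when $B_v(a)=b$ and $B_v(1-a)\sim p$. On $\mathcal C\cap\{A_v=a,\ U_v=b,\ Z^t=z\}$,*
$$\pi^v_t(V_{j+1})\le\frac{p(b)\beta^a_z(b)}{\sum_{b'}p(b')\beta^a_z(b')}.$$

*(d) With $\iota(\mathcal C)=I(Q_v;Z\mid A_v,\mathcal C)$, we have $\sum_{\mathcal C}\mathbb P(\mathcal C)\,\iota(\mathcal C)\le\omega_v$.*

*Proof.* See Appendix A. ∎

Call an event *$v$-blind* if it is determined by $(X,W,M_{-v},Z)$. Let $\mathcal D_v$ be the $v$-blind event that
$$\mathbb P(K_v=1\mid X,M_{-v},G,Z^t)>1/2$$
for some $t$ and some $G\in\{V_1,V_j,V_{j+1},W\}$.

**Lemma 5.** *(a) $\sum_v\mathbb P(\mathcal D_v)\le\Omega/8$.*

*(b) Outside $\mathcal D_v$, we have $\frac13\le\pi_t(G)/\pi^v_t(G)\le3$ for all $t$ and for $G\in\{V_j,V_{j+1}\}$.*

*(c) Every $v$-blind event $\mathcal F$ satisfies $\mathbb P(\mathcal F\setminus\mathcal D_v)\le4\,\mathbb P(\mathcal F,\,M_v=1)$.*

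This lemma reduces the analysis of every round to the case $M_v=1$, in which Bob's words at $v$ are independent of Alice's bit.

*Proof.* See Appendix A. ∎

Let $\sigma_v$ be the first time $t$ at which Alice transmits and $\max_{s<t}\pi^v_s(v)\ge3\theta$. Set $\sigma_v=\infty$ if there is no such time. By Lemma 4(b), the event $\{\sigma_v=t\}$ is determined by $(\Gamma_v,Z^{t-1})$.

Extend the earlier notation by $\mathcal B_0=\mathcal B$, $L_0=k$, and $g_0=\eta_0=1$. For $0\le i\le\ell$, define the $v$-blind events
$$\mathcal E_v=\{V_j=v,\ \text{and }\rho^v_t\notin(\tfrac12,2)\text{ for some }t<\sigma_v\},$$
$$\mathcal L_{v,i}=\{V_j=v,\ U_v\in\mathcal B_i,\ \text{and for some }t\text{ both }\rho^v_t\le2/g_i\text{ and }\pi^v_t(V_{j+1})\ge\theta/3\}.$$
On $\mathcal E_v$, Alice conveys her bit at $v$ before $v$ has been located. On $\mathcal L_{v,i}$, Bob conveys his word while the evidence for Alice's bit is still limited. The next two lemmas charge these events to $\Psi$ and to $\Omega$.

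**Lemma 6.** $\sum_v\mathbb P(\mathcal E_v,\,M_v=1)\le52\,\theta\,\Psi$.

*Proof.* See Appendix B. ∎

**Lemma 7.** *We have $\mathbb P(\mathcal L_{v,0},\,M_v=1)\le4\omega_v/k$. For $1\le i\le\ell$, we have $\mathbb P(\mathcal L_{v,i},\,M_v=1)\le\omega_v/2$.*

*Proof.* See Appendix C. ∎

### D. Counting Alice's Transmissions

Call round $j$ *regular* if $\pi_T(W)\ge\theta$ and, for $v=V_j$, none of $\mathcal D_v$, $\mathcal E_v$, $\mathcal L_{v,0}$ occurs. Define
$$N_{\mathrm{irr}}=\mathbb E[\#\text{irregular rounds}],\qquad N_{\mathrm{ex}}=\mathbb E[T_A-\#\text{regular rounds}],$$
$$\Lambda=N_{\mathrm{irr}}+N_{\mathrm{ex}}+\Omega .$$

**Lemma 8.** *If round $j$ is regular and $v=V_j$, then*
$$\tau_{j-1}<\sigma_v\le\tau_j\qquad\text{and}\qquad\pi^v_{\tau_j}(V_{j+1})\ge\theta/3.\tag{7}$$
*Moreover,*
$$N_{\mathrm{irr}}\le\Big(\frac18+\frac{32}k\Big)\Omega+208\,\theta\,\Psi+o(m).\tag{8}$$

By (7), distinct regular rounds have distinct times $\sigma_{V_j}$. Thus $N_{\mathrm{ex}}\ge0$ is the expected number of Alice's other uses, which we call *extra*.

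*Proof.* Since $\pi_T(W)\ge\theta$, we have $\pi_{\tau_j}(V_{j+1})\ge\theta$. Lemma 5(b) then gives the second claim in (7). As $\mathcal L_{v,0}$ does not occur, $\rho^v_{\tau_j}>2$. As $\mathcal E_v$ does not occur, this forces $\sigma_v\le\tau_j$. At some time $s<\sigma_v$ we have $\pi^v_s(v)\ge3\theta$, and hence $\pi_s(v)\ge\theta$. So $\tau_{j-1}<\sigma_v$.

For (8), first note that
$$\mathbb P(\pi_T(W)<\theta)\le P_{\mathrm e}+\mathbb E\big[\pi_T(\hat W)\mathbf 1\{\pi_T(\hat W)<\tfrac12\}\big]\le P_{\mathrm e}+\mathbb E[1-\pi_T(\hat W)]=2P_{\mathrm e}.$$
By Lemma 5(a) and (c),
$$N_{\mathrm{irr}}\le2mP_{\mathrm e}+\frac\Omega8+4\sum_v\big[\mathbb P(\mathcal E_v,M_v=1)+\mathbb P(\mathcal L_{v,0},M_v=1)\big].$$
Now apply Lemmas 6 and 7 and (6). ∎

We next measure how unreliable Alice's transmission at time $\sigma_v$ is. Suppose $\sigma_v<\infty$ and let $z=Z^{\sigma_v-1}$. For $a,\xi\in\{0,1\}$, put
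$$q_a(\xi)=\frac{\alpha_{z\xi}(a)}{\alpha_z(a)},\qquad\gamma_v=\max_a\min_\xi q_a(\xi).$$
By Lemma 4(a), $q_a$ is the law of the next received bit given the context, the history $z$, and $A_v=a$. Because of the channel noise, $\varepsilon\le\gamma_v\le1/2$. Set $\gamma_v=0$ if $\sigma_v=\infty$.

**Lemma 9.** *For $1\le i\le\ell$,*
$$\sum_{j=1}^m\mathbb P(\gamma_{V_j}\ge g_i)\le85\cdot2^i\Lambda .$$

This lemma expresses, at scale $i$, the choice between confirming Alice's bit and wasting Bob's word.

*Proof.* Let $\mathcal G_v=\{V_j=v,\ \gamma_v\ge g_i\}\setminus\mathcal E_v$. This event is $v$-blind, so Lemma 5(c) gives
$$\sum_j\mathbb P(\gamma_{V_j}\ge g_i)\le N_{\mathrm{irr}}+4\sum_v\mathbb P(\mathcal G_v,M_v=1).\tag{9}$$

Condition on a context $\mathcal C$ at $v$ and on $M_v=1$. Then $\mathcal G_v$ is determined by the history $z$ stopped just before time $\sigma_v$. Fix such a $z$ in $\mathcal G_v$. By Lemma 4(a), $A_v$ is independent of $(B_v(0),B_v(1))$ given $z$. Each value of $A_v$ has posterior probability at least $1/3$, because $\mathcal E_v$ does not occur.

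Choose $a=a(z)$ such that $\min_\xi q_{1-a}(\xi)=\gamma_v$. Let $r(z)$ be the posterior probability that $B_v(a)\in\mathcal B_i$. There are two cases.

*Case 1: $r(z)<\eta_i/2$.* With conditional probability at least $1/3$ we have $A_v=1-a$, and then $O_v=B_v(a)$. In that event, the divergence of the posterior of $O_v$ from its prior $p$ is at least
$$d(\eta_i/2\,\|\,\eta_i)\ge\tfrac12\eta_i(\log e-1)\ge\eta_i/5 .$$
The expected divergence at the stopped history is at most $I(O_v;Z\mid A_v,\mathcal C,K_v=0)$. By the chain rule, this is at most $\iota(\mathcal C)/(1-\delta)$. Since $\mathbb P(M_v=1)=(1-\delta)/2$, Lemma 4(d) yields
$$\frac{\eta_i}{15}\,\mathbb P(\mathcal G_v,\ M_v=1,\ \text{Case 1})\le\frac{\omega_v}2 .$$

*Case 2: $r(z)\ge\eta_i/2$.* With conditional probability at least $\eta_i/6$ we have $A_v=a$ and $U_v\in\mathcal B_i$. Whichever bit is then received, $\rho^v_{\sigma_v}\le2/\gamma_v\le2/g_i$. Hence
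$$\frac{\eta_i}6\,\mathbb P(\mathcal G_v,\ M_v=1,\ \text{Case 2})\le\mathbb P(\mathcal R_v),$$
where $\mathcal R_v=\{V_j=v,\ M_v=1,\ U_v\in\mathcal B_i,\ \sigma_v<\infty,\ \rho^v_{\sigma_v}\le2/g_i\}$.

On $\mathcal R_v$, one of three things happens:

- Round $j$ is irregular.
- Round $j$ is regular and Alice transmits in $(\sigma_v,\tau_j]$. By (7) this use is extra, and it is counted for only one $j$.
- Round $j$ is regular and Alice is silent in $(\sigma_v,\tau_j]$. Then $\rho^v_{\tau_j}\le2/g_i$, so $\mathcal L_{v,i}$ occurs by (7).

By Lemma 7 and (6), $\sum_v\mathbb P(\mathcal R_v)\le N_{\mathrm{irr}}+N_{\mathrm{ex}}+\Omega=\Lambda$. Combining the two cases,
$$\eta_i\sum_v\mathbb P(\mathcal G_v,M_v=1)\le15\,\Omega+6\Lambda\le21\Lambda .$$
Substitute this into (9) and use $\eta_i\ge2^{-i}$. ∎

**Lemma 10.** $\Psi\le2^{21}\Lambda$.

This is the step that needs the intermediate classes. The constant does not depend on $\varepsilon$.

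*Proof.* Expand $\Psi$ by the chain rule in time. Bob's uses contribute zero. A use by Alice at time $t$ contributes at most
$$h\big(\mathbb P(Z_t=1\mid\Xi,Y,W,Z^{t-1})\big)\le1 .$$
On $\{V_j=v,\ \sigma_v=t\}$, the conditioning determines the context at $v$, the bit $A_v$, and $Z^{t-1}$. These in turn determine that event. By concavity of $h$, the expected contribution on the event is at most that of $h(q_{A_v}(1))\le h(\gamma_v)$. Every use by Alice that is not of the form $\sigma_{V_j}$ is extra. Therefore
$$\Psi\le N_{\mathrm{ex}}+\sum_j\mathbb E[h(\gamma_{V_j})].$$

For $\gamma\in[\varepsilon,1/2]$, let $i$ be the least index in $\{1,\dots,\ell\}$ with $\gamma\ge g_i$. It exists because $g_\ell\le\varepsilon$, and $i\ge2$ because $g_1=4$. With $s=i-1$, we have $\gamma<g_s=16s^44^{-s}$. Hence
$$h(\gamma)\le\gamma\log(e/\gamma)\le3\gamma^{3/4}\le24\,s^3\,2^{-3s/2}.$$
Lemma 9 now gives
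$$\sum_j\mathbb E[h(\gamma_{V_j})]\le\sum_{s\ge1}24\,s^3\,2^{-3s/2}\cdot85\cdot2^{s+1}\Lambda=4080\,\Lambda\sum_{s\ge1}s^32^{-s/2}.$$
The last series is less than 420, and $1+4080\cdot420<2^{21}$. ∎

**Proposition 11 (Converse).** $C_{\mathrm{fb}}(\varepsilon)\le1-2^{-147}\sqrt\varepsilon$.

*Proof.* By (8) and Lemma 10,
$$N_{\mathrm{irr}}\le\Big(\frac18+\frac{32}k+208\cdot2^{21}\theta\Big)\Lambda+o(m)\le\frac\Lambda4+o(m).$$
By definition, $\mathbb E[T_A]=m+N_{\mathrm{ex}}-N_{\mathrm{irr}}$. Adding (5), we obtain
$$\mathbb E[T]\ge m\mu+\Lambda-2N_{\mathrm{irr}}-o(m)\ge m\mu+\frac\Lambda2-o(m).\tag{10}$$

In every regular round, $\gamma_{V_j}\ge\varepsilon\ge g_\ell$. Lemma 9 with $i=\ell$ therefore gives
$$m\le N_{\mathrm{irr}}+85\cdot2^\ell\Lambda\le\frac{341\,\Lambda}{\sqrt\varepsilon}.\tag{11}$$
Recall that $m\mu=n-o(n)$ and $\mu\le4k$. From (4), (10), and (11),
$$\liminf_{n\to\infty}\frac{N_n}n\ge1+\frac{\sqrt\varepsilon}{2728\,k}.$$
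Every achievable rate is thus at most $1-\sqrt\varepsilon/(5456\,k)$. Since $k=2^{134}$, the proposition follows. ∎

## VI. Conclusion

The interactive capacity of the BSC with noiseless feedback is $1-\Theta(\sqrt\varepsilon)$. Feedback lets a sender notice each error at once, but in a general protocol the sender may not get an early turn in which to report it. Two questions remain open: whether $(1-C_{\mathrm{fb}}(\varepsilon))/\sqrt\varepsilon$ converges as $\varepsilon\to0$, and if so, to what value.

## Appendix A. Proofs of Lemmas 4 and 5

*Proof of Lemma 4.* (a) The event $\{V_j=v\}$ fixes $A_u$ and $U_u$ at the strict ancestors of $v$. So $\mathcal C$ is an intersection of events, each concerning a single vertex other than $v$. The vertices therefore remain independent given $\mathcal C$, and $v$ keeps its prior law.

At each $u\ne v$, either $A_u$ is fixed, or $M_u=1$ and $A_u$ is uniform and independent of $(B_u(0),B_u(1))$. Hence $X_{-v}$ and $Y_{-v}$ are independent given $\mathcal C$. Also, $X_{-v}$ has the same law as it has given $\Gamma_v$. Averaging $f^A_z(X)f^B_z(Y)$ proves the claim, with
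$$\beta_z(b_0,b_1)=\mathbb E[f^B_z(Y)\mid\mathcal C,\ B_v(0)=b_0,\ B_v(1)=b_1].$$

(b) Given $(X,M,Z^t)$, the posterior of $Y$ is proportional to $\mathbb P(Y=y\mid\Xi)f^B_{Z^t}(y)$. It does not change when Alice transmits. When $M_v=1$, the variable $\Gamma_v$ determines $\Xi$. Whether $V_j=v$ is determined by $Y$ and Alice's bits at the strict ancestors of $v$, and these bits are part of $\Gamma_v$.

(c) Write $\pi^v_t(V_{j+1})$ as $\pi^v_t(v)\le1$ times the posterior probability of $B_v(a)=b$ given $V_j=v$. Given $X$, $M_{-v}$, $M_v=1$, and $V_j=v$, the input $Y$ has the same law as it has given $\mathcal C\cap\{M_v=1\}$. In particular, $B_v(0)$ and $B_v(1)$ are i.i.d. with law $p$. Bayes' rule gives the stated ratio.

(d) The sum is at most $I(Q_v;Z\mid A_v,\Gamma_v,\mathbf 1\{V_j=v\})$. These conditioning variables are functions of $(X,W,M_{-v})$, which is independent of $Q_v$. Apply (1). ∎

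*Proof of Lemma 5.* (a) Fix one of the four choices of $G$. Given $(X,M_{-v},G)$, the bit $K_v$ is Bernoulli($\delta$). Stop at the first time its posterior exceeds $1/2$. If this happens, the divergence from the prior is at least $d(\frac12\|\delta)\ge64$. By data processing and (1), it happens with probability at most
$$\tfrac1{64}\,I(K_v;Z\mid X,M_{-v},G)\le\omega_v/64 .$$
Sum over the four choices and over $v$, and use (6).

(b) The fair bit $S_v$ is independent of $(K_v,X,M_{-v},W,Z)$. So outside $\mathcal D_v$, for all $t$ and all four choices of $G$,
$$\mathbb P(M_v=1\mid X,M_{-v},G,Z^t)=\tfrac12\,\mathbb P(K_v=0\mid X,M_{-v},G,Z^t)\in[\tfrac14,\tfrac12].\tag{12}$$
If $M_v=1$, the ratio in the claim equals 1. Suppose $M_v=0$, and abbreviate $F=(X,M_{-v},Z^t)$. By Bayes' rule,
$$\frac{\pi_t(G)}{\pi^v_t(G)}=\frac{\mathbb P(M_v=0\mid F,G)}{\mathbb P(M_v=0\mid F)}\cdot\frac{\mathbb P(M_v=1\mid F)}{\mathbb P(M_v=1\mid F,G)}.$$
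Since $V_1$ is constant, (12) applies to all four probabilities. The first factor lies in $[\frac23,\frac32]$ and the second in $[\frac12,2]$.

(c) The event $\mathcal F\setminus\mathcal D_v$ is determined by $(X,W,M_{-v},Z)$. Apply (12) with $G=W$ and $t=T$. ∎

## Appendix B. Proof of Lemma 6

For any $v\in\mathcal V_j$, on or off the path, let $\zeta$ be the first time at which $\rho^v_t\notin(\frac12,2)$. This condition is symmetric in $A_v$, so $\zeta$ is a stopping time given $\Gamma_v$. Let
$$\mathcal F_v=\{M_v=1,\ \zeta<\sigma_v\}.$$
Then $\mathcal E_v\cap\{M_v=1\}=\mathcal F_v\cap\{V_j=v\}$.

On $\mathcal F_v$, Alice transmits at time $\zeta<\sigma_v$. By Lemma 4(b) and the definition of $\sigma_v$,
$$\mathbb P(V_j=v\mid\Gamma_v,M_v=1,Z^\zeta)=\pi^v_\zeta(v)=\pi^v_{\zeta-1}(v)<3\theta .$$
Consequently,
$$\mathbb P(\mathcal E_v,M_v=1)\le\frac{3\theta}{1-3\theta}\,\mathbb P(\mathcal F_v,V_j\ne v)\le4\theta\,\mathbb P(\mathcal F_v,V_j\ne v).\tag{13}$$

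Order $\mathcal V$ so that ancestors precede descendants. By the chain rule,
$$\Psi=\sum_vI(A_v;Z\mid\Xi,Y,W,A_{<v}).$$
Let $\mathcal J_v=\{M_v=1,\ V_j\ne v\}$. Given $(\Xi,Y)$, the bits $A_u$ with $M_u=1$ are independent and uniform. Specifying $W$ fixes only those on the path. So on $\mathcal J_v$, the bit $A_v$ is uniform given $(\Xi,Y,W,A_{<v})$.

Put $F=(M_v,\Gamma_v,Y,Z^{\zeta\wedge T})$. This is a function of $(\Xi,Y,W,A_{<v},Z)$, and it determines $\mathcal J_v$. By concavity of $h$,
$$I(A_v;Z\mid\Xi,Y,W,A_{<v})\ge\mathbb E\big[\mathbf 1_{\mathcal J_v}\big(1-h(\mathbb P(A_v=1\mid F))\big)\big].$$
Recall that $X$ and $Y$ are independent given $\Xi$. So when $M_v=1$, the posterior of $A_v$ given $F$ is proportional to $\alpha_{Z^{\zeta\wedge T}}(\cdot)$. On $\mathcal F_v$, it gives one value probability at most $1/3$. Since $1-h(1/3)>1/13$,
$$\sum_v\mathbb P(\mathcal F_v,V_j\ne v)\le13\,\Psi .$$
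Together with (13), this proves the lemma. ∎

## Appendix C. Proof of Lemma 7

Fix $v$, an index $0\le i\le\ell$, and a context $\mathcal C$ at $v$. We compare $\mathcal L_{v,i}$ with the event in which the same history occurs but Alice holds the opposite bit. In that event, the word that Bob has conveyed lies off the path.

For $a\in\{0,1\}$ and $b\in\mathcal B_i$, let $\mathcal Z(a,b)$ be the set of histories $z$ that satisfy
$$\alpha_z(a)\le\frac2{g_i}\,\alpha_z(1-a)\qquad\text{and}\qquad p(b)\beta^a_z(b)\ge\frac\theta3\sum_{b'}p(b')\beta^a_z(b'),\tag{14}$$
and have no proper prefix that does so. By Lemma 4(a) and (c),
$$\mathbb P(\mathcal L_{v,i}\mid\mathcal C,M_v=1)\le\lambda:=\sum_a\sum_{b\in\mathcal B_i}\sum_{z\in\mathcal Z(a,b)}\tfrac12\,p(b)\,\alpha_z(a)\,\beta^a_z(b).\tag{15}$$

Let $\mathcal K=\{K_v=0\}$ if $i=0$, and $\mathcal K=\{K_v=1,\ O_v\in\mathcal B_i\}$ if $i\ge1$. Its probability is $1-\delta$ in the first case and $\delta w_i$ in the second. Given $\mathcal C\cap\mathcal K$, the variables $A_v,U_v,O_v$ are independent. The word $O_v$ has the law $p_i(b)=p(b)/\eta_i$ on $\mathcal B_i$, and $p_i(b)\le2^{-L_i}$.

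Let $P$ be the law of $(O_v,A_v,Z)$ given $\mathcal C\cap\mathcal K$. Let $P'$ be the product of its marginals on $O_v$ and on $(A_v,Z)$. Since $\mathcal K$ is determined by $Q_v$, the chain rule gives
$$\iota(\mathcal C)\ge\mathbb P(\mathcal K)\,I(O_v;Z\mid A_v,\mathcal C\cap\mathcal K)=\mathbb P(\mathcal K)\,D(P\|P').\tag{16}$$

Let $\mathcal F$ be the event that $Z$ has a prefix in $\mathcal Z(1-A_v,O_v)$. Each set $\mathcal Z(a,b)$ is prefix-free. So, with the same ranges of summation as in (15),
$$P(\mathcal F)=\sum_{a,b,z}\tfrac12\,p_i(b)\,\alpha_z(1-a)\,\beta^a_z(b),$$
$$P'(\mathcal F)=\sum_{a,b,z}\tfrac12\,p_i(b)\,\alpha_z(1-a)\sum_{b'\in\mathcal B_i}p_i(b')\beta^a_z(b').$$
The first condition in (14) gives $P(\mathcal F)\ge g_i\lambda/(2\eta_i)$. The second gives
$$\sum_{b'\in\mathcal B_i}p_i(b')\beta^a_z(b')\le\frac3\theta\,p_i(b)\,\beta^a_z(b)\le\frac3\theta\,2^{-L_i}\beta^a_z(b),$$
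so that $P'(\mathcal F)\le(3/\theta)2^{-L_i}P(\mathcal F)$. By (2) and $L_i\ge k\ge16$,
$$D(P\|P')\ge P(\mathcal F)\Big(L_i-\frac k2-\log(3e)\Big)\ge\frac{g_i\lambda}{2\eta_i}\cdot\frac{L_i}4.\tag{17}$$

Combine (15)–(17) with $\mathbb P(M_v=1\mid\mathcal C)=(1-\delta)/2$, and average over contexts using Lemma 4(d). This yields
$$\mathbb P(\mathcal L_{v,i},M_v=1)\le\frac{4(1-\delta)\,\eta_i}{\mathbb P(\mathcal K)\,g_i\,L_i}\;\omega_v .$$
For $i=0$ the coefficient equals $4/k$. For $i\ge1$, (3) shows that it is at most
$$\frac{4\cdot2^{1-i}}{\delta w_i\cdot4^{-i}w_i^{-2}\cdot k2^iw_i}=\frac8{\delta k}=\frac12.\qquad∎$$
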